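# An explicit bound on the scattering size for the planar cubic NLS and the mass-critical Hartree equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dodson proved that solutions of the defocusing cubic Schrödinger equation on $\mathbb R^2$ have spacetime $L^4$ norm bounded by some function of the mass $M$. His proof is by contradiction and does not estimate this function. We prove the bound $\exp(C(1+M)^C)$, with no symmetry assumption. The same proof covers the defocusing mass-critical Hartree equation in every dimension $d\ge3$, and it is uniform in the number of components.

## 1. Introduction

Let $d\ge2$ and let $\mathbb H$ be a separable complex Hilbert space. We consider
$$i\partial_tu+\Delta u=\big(|\nabla|^{2-d}|u|^2\big)u,\qquad u:\mathbb R\times\mathbb R^d\to\mathbb H. \tag{1.1}$$
For $d=2$ and $\mathbb H=\mathbb C$ this is the defocusing cubic NLS. For $d\ge3$ the operator $|\nabla|^{2-d}$ is convolution with $c_d|x|^{-2}$, so (1.1) is the mass-critical Hartree equation. The case $\mathbb H=\ell^2$ covers trace-class density matrices.

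The mass $M=\|u(t)\|_2^2$ is conserved and scale invariant. The scattering size of $u$ is its norm in
$$Y=L^4_tL_x^{2d/(d-1)},$$
which is $L^4_{t,x}$ when $d=2$.

**Previous results.** For the planar cubic NLS, Killip, Tao and Visan [KTV] (radial data) and Dodson [D] (all data) proved that $\|u\|_Y\le f(M)$ for some finite function $f$. Both proofs extract a minimal counterexample by compactness.

Wang [W] recently gave a direct proof of Dodson's theorem and extended it to finite Hamiltonian systems. His main theorems assert finiteness for each datum and state no bound in terms of the mass. The known passage from finiteness to a uniform bound is again by compactness [T2].

For the Hartree equation, scattering was proved for radial data by Miao, Xu and Zhao [MXZ], and for all data in [H].

To my knowledge, no explicit bound on $f(M)$ for large $M$ was known for any of these equations, even for radial data. For the energy-critical NLS with radial data, Tao [T1] improved Bourgain's tower-type bound [B] to one of exponential type. We prove a bound of that type for (1.1) and arbitrary data.

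**Theorem.** *For each $d\ge2$ there is a constant $C$, independent of $\mathbb H$, with the following property. For every $u_0\in L^2(\mathbb R^d;\mathbb H)$ of mass $M$, the solution of (1.1) with datum $u_0$ is global, scatters in both time directions, and satisfies*
$$\|u\|_{Y(\mathbb R\times\mathbb R^d)}\le\exp\big(C(1+M)^{10^4}\big).$$

The new assertion is the bound. The proof uses none of the large-data scattering theorems above. The exponent $10^4$ is not optimized, and I do not know whether a polynomial bound holds.

**Method and credit.** One step of the proof parallels an idea of Cheng, Guo, Guo, Liao and Shen [CGGLS]. When there is a large gap between scales, they discard the nonresonant interactions between Hermite modes. What remains is a Hilbert-space-valued effective system with its own energy and interaction Morawetz estimate.

Here there is no confining potential, and the modes are the pieces of $u$ in separated frequency cubes. If the distribution of relative frequencies has a gap, we reduce $u$ to an effective system for these pieces and show that the system is inactive (Proposition 6.1). The errors are polynomial in $M$ and independent of the scattering size. At a fixed time, only polynomially many scales can fail to lie in a gap. A nested-interval argument, in the spirit of [B, T1], then gives the theorem.

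The interaction Morawetz estimate is due to [CKSTT], and in the plane to [CGT, PV]. Its use to prove bilinear estimates follows [PV, D, IT]. The $U^p$ and $V^p$ spaces come from [KT, HHK].

## 2. Conventions and quoted facts

Until the last step, $\mathbb H$ is finite-dimensional and all data lie in $H^\infty=\bigcap_sH^s$. Implicit constants depend only on $d$. We write $f\cdot\bar g$ for the inner product in $\mathbb H$, and $f\otimes\bar g$ for the rank-one matrix, with the Hilbert–Schmidt norm.

The Fourier transform is unitary. The symbols $\Pi_{\le N}$, $\Pi_{>N}$ and so on denote sharp cutoffs in $|\xi|$. Put $\tau_yf=f(\cdot+y)$ and $\delta_y=\tau_y-1$. For a multiplier $P=\int\check P(y)\tau_y\,dy$, let $|P|$ be the total variation of $\check P$.

On a compact time interval $I$ we use the norms $\big(\int_I\int\varrho(\xi)|\hat f(t,\xi)|^2d\xi\,dt\big)^{1/2}$ with the following weights.

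| norm | weight $\varrho$ |
|---|---|
| $A$ | $\lvert\xi\rvert^{2-d}\min(1,\lvert\xi\rvert)$ |
| $A'$ | the reciprocal of the weight of $A$ |
| $B$ | $\lvert\xi\rvert^{3-d}$ |
| $E$ | $\lvert\xi\rvert^{d-1}$ |

We write $A(J)$ and so on for a subinterval $J$. Comparing weights gives
$$\||\nabla|^{2-d}f\|_E=\|f\|_B,\qquad\Big|\iint f\,\nabla W\Big|\le\|W\|_E\|f\|_B,\qquad\|\delta_yW\|_{A'}\lesssim(|y|^{1/2}+|y|)\|W\|_E. \tag{2.1}$$
If $\hat W$ is supported in the unit ball, then also
$$\|\nabla W\|_{A'}\le\|W\|_E,\qquad\|\delta_yW\|_{A'}\le|y|\|W\|_E. \tag{2.2}$$

*Rescaling frequency $\ell$ to $1$* means replacing a solution $w$ by $\ell^{-d/2}w(t/\ell^2,x/\ell)$, and a potential $W$ by $\ell^{-2}W(t/\ell^2,x/\ell)$. This multiplies $\|W\|_E$ and $\|w\cdot\bar w'\|_B$ by $\ell^{-1/2}$. The $A$ norm of the rescaled product $w\cdot\bar w'$ equals the norm of the original product with $\min(1,|\xi|)$ replaced by $\min(1,|\xi|/\ell)$.

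We use three standard facts.

**(F1)** The Strichartz estimates hold for $Y$ and its dual. Data in $H^\infty$ give global solutions of (1.1) in $C(\mathbb R;H^\infty)$, because the equation is defocusing and energy-subcritical [C]. The Strichartz constants are independent of $\mathbb H$, by Minkowski's inequality.

**(F2)** If $|\partial^\alpha\beta(z)|\le C_\alpha|z|^{-|\alpha|}$ for all $\alpha$, then multiplication by $\beta$, or by any translate of $\beta$, is bounded in the fixed-time $A$ and $B$ norms. This is the weighted Mikhlin theorem [KW], applied in the variable $\xi$. It applies because $|\xi|^{2-d}$, $|\xi|^{3-d}$ and their minimum are Muckenhoupt $A_2$ weights.

**(F3)** For a continuous Hilbert-space-valued function $\phi$ on $I$, let $\|\phi\|_{V^2}$ be the sum of its supremum norm and its $2$-variation. For each $p>2$ we can write $\phi=\sum c_n\phi_n$ with $\sum|c_n|\lesssim_p\|\phi\|_{V^2}$. Here each $\phi_n$ is a step function $\sum_J1_Jf_J$ with $\sum_J\|f_J\|^p\le1$. This is the embedding $V^2\subset U^p$ [KT, HHK].

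## 3. The pair distribution

For $f,g\in H^\infty$ define
$$G(z,\xi)=\mathcal F_x\big[f(x+z)\otimes\bar g(x)\big](\xi)=(2\pi)^{-d/2}\int e^{iz\cdot(\eta+\xi)}\hat f(\eta+\xi)\otimes\overline{\hat g(\eta)}\,d\eta, \tag{3.1}$$
and put $F_{f,g}=|G|^2$. This squared ambiguity function serves as a joint distribution of relative position $z$ and relative frequency $\xi$. Double integrals of $F$ are taken in $dz\,d\xi$.

Let $\gamma_f^y=\tau_yf\cdot\bar f$, so that $\gamma^0_f=|f|^2$. Plancherel's theorem gives
$$\iint\beta(z)e^{iy\cdot\xi}F_{f,g}=\iint\beta(x-x')\gamma^y_f(x)\overline{\gamma^y_g(x')}\,dx\,dx', \tag{3.2}$$
$$\iint\chi(\xi)F_{f,g}=\iint\chi(\xi-\eta)|\hat f(\xi)|^2|\hat g(\eta)|^2d\xi\,d\eta. \tag{3.3}$$

Let $\Gamma(y)=(4\pi)^{-d/2}e^{-|y|^2/4}$, so that $\int\Gamma(y)e^{iy\cdot\xi}dy=e^{-|\xi|^2}$. If $\beta$ is the even convolution kernel of a multiplier $\varphi(D)$, then (3.2) gives
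$$\iint\beta(z)(1-e^{-|\xi|^2})F_{f,g}=\langle\varphi(D)|f|^2,|g|^2\rangle-\int\Gamma(y)\langle\varphi(D)\gamma_f^y,\gamma_g^y\rangle\,dy. \tag{3.4}$$

For $\mu,N>0$ put $\beta_\mu(z)=\mu z/\langle\mu z\rangle$ and
$$h_\mu(z,\xi)=\xi\cdot\nabla_z(\beta_\mu\cdot\xi)=\mu\frac{|\xi|^2+\mu^2|z\wedge\xi|^2}{\langle\mu z\rangle^3},\qquad T_{\mu,N}(f,g)=\frac1N\iint h_\mu e^{-|\xi|^2/N^2}F_{f,g}.$$
Here $|z\wedge\xi|^2=|z|^2|\xi|^2-(z\cdot\xi)^2$. As $\mu\to\infty$, $h_\mu$ tends to $h_\infty=|z\wedge\xi|^2/|z|^3$.

Since $\min(1,s^2)\lesssim\sum_{j\ge0}4^{-j}s^2e^{-s^2/4^j}$, we have
$$\iint\langle\mu z\rangle^{-3}\min\Big(1,\frac{|\xi|^2}{N^2}\Big)F_{f,g}\lesssim\frac1{\mu N}\sum_{j\ge0}2^{-j}T_{\mu,2^jN}(f,g). \tag{3.5}$$

**Lemma 3.1.** *Let $\rho=|f|^2$ and $N>0$.*

*(a) If the kernel $\beta$ of $\varphi(D)$ is the Dirac mass or a positive superposition of centered radial Gaussians, then*
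$$\int\varphi(\xi)(1-e^{-|\xi|^2/N^2})|\widehat{f\cdot\bar g}|^2d\xi\le2\iint\beta(z)(1-e^{-|\xi|^2/N^2})F_{f,g}.$$

*(b)* $\displaystyle\int|\xi|^{3-d}|\hat\rho|^2d\xi\lesssim\iint h_\infty F_{f,f}$.

*(c)* $\displaystyle\frac1N\int|\xi|^{3-d}e^{-|\xi|^2/N^2}|\hat\rho|^2d\xi\lesssim\sum_{j\ge0}2^{-j}T_{N,2^jN}(f,f)$.

*Proof.* (a) The kernel
$$\mathcal K(x,x')=f(x+y)\otimes\bar g(x'+y)-f(x)\otimes\bar g(x')$$
defines an operator of rank at most two. Write a Gaussian $\beta$ as $\beta(x-x')=\int\psi_c(x)^2\psi_c(x')^2dc$, where $\psi_c=\psi(\cdot-c)$ and $\psi$ is Gaussian. Integrating the inequality $|\mathrm{Tr}(\psi_c\mathcal K\psi_c)|^2\le2\|\psi_c\mathcal K\psi_c\|_{HS}^2$ in $c$ gives
$$\int\varphi\,|e^{iy\cdot\xi}-1|^2|\widehat{f\cdot\bar g}|^2d\xi\le2\iint\beta\,|e^{iy\cdot\xi}-1|^2F_{f,g}.$$
For the Dirac mass, apply the same trace inequality to the matrix $\mathcal K(x,x)$. Now average in $y$ against $N^d\Gamma(Ny)$.

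(b) Let $\partial$ be a directional derivative and put $\alpha=\partial f\cdot\bar f$. Then
$$|\partial f(x)\otimes\bar f(x')+f(x)\otimes\partial\bar f(x')|^2\ge2|\alpha(x)\alpha(x')|+2\,\mathrm{Re}\big(\alpha(x)\alpha(x')\big)\ge\partial\rho(x)\,\partial\rho(x').$$
Sum over an orthonormal basis of $(x-x')^\perp$ and integrate against $|x-x'|^{-1}$. The left side becomes $\iint h_\infty F_{f,f}$. The right side becomes
$$\sum_{j,k}\iint(\partial_j\partial_k|\cdot|)(x-x')\,\partial_j\rho(x)\,\partial_k\rho(x')\,dx\,dx'=c\int|\xi|^{3-d}|\hat\rho|^2d\xi,\qquad c>0.$$

(c) By scaling we may take $N=1$. Let $f_\zeta=e^{-|D-\zeta|^2}f$, and let $G$ and $G_\zeta$ be the amplitudes (3.1) of $(f,f)$ and $(f_\zeta,f_\zeta)$. Completing the square gives
$$G_\zeta(z,\xi)=c\,e^{-|\xi|^2/2}\int e^{-|y|^2/8}e^{-iy\cdot(\zeta+\xi/2)}G(z+y,\xi)\,dy.$$
Apply Plancherel in $\zeta$ to this identity and to its trace at $z=0$:
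$$\int F_{f_\zeta,f_\zeta}\,d\zeta=c'e^{-|\xi|^2}\,\Gamma*_zF_{f,f},\qquad\int\big|\widehat{|f_\zeta|^2}\big|^2d\zeta=c'e^{-|\xi|^2}\int\Gamma(y)|\widehat{\gamma^y_f}|^2dy.$$

Next, $\Gamma*_zh_\infty\lesssim h_1$. Indeed, when $|z|\ge1$ and $|y|\le|z|/2$, we have $h_\infty(z+y,\xi)\lesssim|z|^{-3}(|z\wedge\xi|^2+|y|^2|\xi|^2)$. In the remaining cases, use $h_\infty(z+y,\xi)\le|\xi|^2/|z+y|$ and the decay of $\Gamma$.

Put $\varphi=|\xi|^{3-d}e^{-|\xi|^2}$. Applying (b) to $f_\zeta$ and integrating in $\zeta$, we obtain
$$\int\Gamma(y)\langle\varphi(D)\gamma_f^y,\gamma_f^y\rangle\,dy\lesssim T_{1,1}(f,f).$$
A dyadic decomposition shows that the kernel of $\varphi(D)$ is $O(\langle z\rangle^{-3})$. So (3.4) and (3.5) give (c). ∎

## 4. Linear waves in a potential

A *potential* is a real function $W$ with $\langle\xi\rangle^n\hat W\in C(I;L^1)$ for all $n$. A *wave* is a solution on $I$ of
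$$i\partial_tw+\Delta w=Ww,\qquad\|W\|_E\le1.$$
It is a *unit wave* if $\|w(t)\|_2=1$. A spatial translate of a wave is a wave for the translated potential. No constant below depends on $I$.

Let $w,w'$ be waves with potentials $W,W'$, and let $F=F_{w,w'}$. By (3.1), the free flow transports $F$ with velocity $2\xi$ in $z$. The potential contributes $-i(\delta_yW)\gamma_w^y$ to $\partial_t\gamma_w^y$. Hence, for smooth $\beta$ with $\beta$ and $\nabla\beta$ bounded,
$$\begin{aligned}\frac d{dt}\iint\beta e^{iy\cdot\xi}F={}&2\iint(\xi\cdot\nabla\beta)e^{iy\cdot\xi}F\\&-i\iint\beta(x-x')\big[\delta_yW(x)-\delta_yW'(x')\big]\gamma_w^y(x)\overline{\gamma_{w'}^y(x')}\,dx\,dx'.\end{aligned} \tag{4.1}$$

**Proposition 4.1.** *Let $w,w'$ be unit waves, and put $b=\|W\|_E+\|W'\|_E$. Let $\mu>0$ and $N\ge1$.*

*(a)* $\|w\cdot\bar w'\|_A\lesssim1$.

*(b)* $\displaystyle\int_IT_{\mu,N}(w,w')\,dt\lesssim\sum_{t\in\partial I}\iint\frac{|\xi|}Ne^{-|\xi|^2/N^2}F(t)+bN^{-1/2}$.

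*(c) The quantity $\iint e^{-|\xi|^2/N^2}F(t)$ varies by $O(bN^{-1/2})$ on $I$.*

*(d) For multipliers $P$ and $P'$,*
$$\int_I\iint\langle\mu z\rangle^{-3}\min\Big(1,\frac{|\xi|^2}{N^2}\Big)F_{Pw,P'w'}\,dt\lesssim\frac{|P|^2|P'|^2}{\mu N}.$$

*Proof.* Let $X$ be the supremum of $\|f\cdot\bar g\|_A$ as $f$ and $g$ range over the translates of $w$ and $w'$. It is finite because these products are bounded in $L^1\cap L^2$ and $I$ is compact.

Let $\beta$ be $1$ or a component of $\beta_\mu$. Then (F2) holds uniformly in $\mu$. In the term of (4.1) containing $\delta_yW(x)$, integrate first in $x$ using (F2), and then use $\|\gamma_{w'}^y\|_{L^1}\le1$. Treat the term containing $\delta_yW'$ symmetrically. By (2.1), the last line of (4.1) has $L^1(I)$ norm $O((|y|^{1/2}+|y|)bX)$.

Superpose (4.1) in $y$ to produce the symbols
$$\beta_\mu(z)\cdot\frac\xi Ne^{-|\xi|^2/N^2}\qquad\text{and}\qquad e^{-|\xi|^2/N^2}.$$
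This proves (b) and (c) with $bX$ in place of $b$, for every pair of translates.

To bound $X$, note that
$$\min(1,|\xi|)\sim\sum_{N=1,2,4,\dots}\frac{|\xi|}Ne^{-|\xi|^2/N^2}.$$
In particular, the boundary terms in (b) sum to $O(1)$ over these $N$. Write $f\cdot\bar g=\frac14\sum_{c^4=1}c|f+cg|^2$, and observe that
$$F_{f+cg,f+cg}\le4(F_{f,f}+F_{f,g}+F_{g,f}+F_{g,g}).$$
Lemma 3.1(c), summed over $N$, now gives $X^2\lesssim1+bX$. So $X\lesssim1$, which proves (a), (b) and (c).

For $P=P'=1$, part (d) follows from (b) and (3.5). It therefore holds for all translates of $w$ and $w'$. The square root of its left side is a weighted $L^2$ norm of the sesquilinear amplitude $G$. Minkowski's inequality gives the general case. ∎

**Corollary 4.2.** *Let $w,w'$ be unit waves and let $N\ge1$.*

*(a) If the symbols of $P$ and $P'$ have supports at distance at least $N$, then*
$$\int_I\iint\langle x-x'\rangle^{-2}|Pw(x)|^2|P'w'(x')|^2dx\,dx'dt\lesssim N^{-1}|P|^2|P'|^2.$$

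*(b) If the symbol of $P$ is supported in $|\xi|\le2\mu$, then*
$$\|\Pi_{\ge N}(w\cdot\overline{Pw'})\|_A^2\lesssim(\mu/N)|P|^2.$$

*Proof.* (a) By (3.2), the left side equals $\int_I\iint\langle z\rangle^{-2}F_{Pw,P'w'}\,dt$. This $F$ vanishes for $|\xi|<N$. Now use Proposition 4.1(d) and
$$\langle z\rangle^{-2}\lesssim\sum_{\mu=1,\frac12,\frac14,\dots}\mu^2\langle\mu z\rangle^{-3}.$$

(b) For $\mu>N$, use Proposition 4.1(a) and Minkowski's inequality. Let $\mu\le N$. By (3.1), the function $z\mapsto F_{w,Pw'}(z,\xi)$ has Fourier support in the ball of radius $4\mu$. Hence
$$F_{w,Pw'}(0,\xi)\lesssim\mu^d\int\langle\mu z\rangle^{-3}F_{w,Pw'}(z,\xi)\,dz.$$
Lemma 3.1(a) for the Dirac mass and Proposition 4.1(d) bound the left side of (b) by a constant times $N^{2-d}\mu^d(\mu N)^{-1}|P|^2\le(\mu/N)|P|^2$. ∎

The next estimate says that a wave whose own density is small in $A$ interacts weakly with every other wave.

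**Proposition 4.3.** *For unit waves $w,w'$ and every interval $J\subset I$,*
$$\|w\cdot\bar w'\|_{A(J)}^2\lesssim\omega^{1/7},\qquad\text{where}\quad\omega=\||w'|^2\|_{A(J)}^2+\|W\|_{E(J)}^2+\|W'\|_{E(J)}^2.$$

*Proof.* All norms are taken on $J$. We first show that, for $0<\theta\le1$,
$$\||w'|^2\|_A^2\le\theta\quad\Longrightarrow\quad\|\Pi_{\ge1}(w\cdot\bar w')\|_A^2\lesssim\theta^{1/6}. \tag{4.2}$$

Let $\beta$ be the kernel of $\langle D\rangle^{2-d}$. For $d=2$ it is the Dirac mass. For $d\ge3$ it is a Bessel kernel, which is an integrable positive superposition of Gaussians with exponential decay. By Lemma 3.1(a), it suffices to bound
$$\Theta(w,w')=\int_J\iint\beta(z)(1-e^{-|\xi|^2})F_{w,w'}\,dt\ \ge0.$$

For $0<\mu\le1$ define the positive form
$$[f,g]_\mu=\int_J\big\langle\langle D\rangle^{2-d}(1-e^{\Delta/\mu^2})f,g\big\rangle dt.$$
Then $[f,f]_\mu$ is nonincreasing in $\mu$, and $[f,f]_\mu\le\mu^{-1}\|f\|_A^2$.

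The kernel of $\langle D\rangle^{2-d}e^{\Delta/\mu^2}$ is $O(\mu^d\langle\mu z\rangle^{-3})$. Apply (3.4) to this kernel and to $\beta$, and subtract. By Proposition 4.1(d) with $N=1$,
$$\Theta(w,w')=[|w|^2,|w'|^2]_\mu-\int\Gamma(y)[\gamma_w^y,\gamma_{w'}^y]_\mu\,dy+O(\mu). \tag{4.3}$$

Put
$$\Sigma_\mu(w)=[|w|^2,|w|^2]_\mu+\int\Gamma(y)[\gamma_w^y,\gamma_w^y]_\mu\,dy.$$
Since $\Theta(w,w)\ge0$, identity (4.3) for the pair $(w,w)$ gives
$$\Sigma_\mu(w)\lesssim\mu^{-1}\||w|^2\|_A^2+\mu.$$
The same holds for $w'$.

Take $\mu=\theta^{1/6}$. Then $\Sigma_\mu(w)\lesssim\theta^{-1/6}$ by Proposition 4.1(a). By monotonicity, $\Sigma_\mu(w')\le\Sigma_{\theta^{1/2}}(w')\lesssim\theta^{1/2}$. Cauchy–Schwarz in (4.3) gives $\Theta(w,w')\lesssim\theta^{1/6}$, which proves (4.2).

To prove the proposition, we may assume $0<\omega\le1$. Rescale frequency $\ell=\omega^{1/7}$ to $1$. The rescaled potentials have squared $E$ norm at most $\omega/\ell\le1$, and (4.2) applies with $\theta=\omega/\ell$. Return to the original variables. Frequencies above $\ell$ contribute $O((\omega/\ell)^{1/6})$ to $\|w\cdot\bar w'\|_A^2$. By the rescaled Proposition 4.1(a), frequencies below $\ell$ contribute $O(\ell)$. Both contributions are $O(\omega^{1/7})$. ∎

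Now fix a potential with $\|W\|_E\le1$ and a time $t_0\in I$. Let $U(t)$ be its unitary propagator, with $U(t_0)=1$. Define
$$\|f\|_V=\|U(t)^{-1}f(t)\|_{V^2}.$$
This norm is finite for $f\in C^1(I;H^\infty)$. From now on, $\eta_0=1/400$.

**Lemma 4.4.** *The following estimates hold.*

*(a)* $\|f\cdot\bar g\|_A\lesssim\|f\|_V\|g\|_V$.

*(b) If $w$ is a unit wave for $W$, then*
$$\|f\cdot\bar w\|_A\lesssim\|f\|_V\big(\||w|^2\|_A+\|W\|_E\big)^{1/7}.$$

*(c) If $N\ge1$, $|P|\lesssim1$, and the symbol of $P$ is supported in $|\xi|\le2\mu$, then*
$$\|\Pi_{\ge N}(f\cdot\overline{Pg})\|_A\lesssim(\mu/N)^{1/2-\eta_0}\|f\|_V\|g\|_V.$$

*Proof.* For a unit wave $w$, put $\omega_w(J)=\||w|^2\|_{A(J)}^2+\|W\|_{E(J)}^2$. This is additive in $J$, and $\omega_w(I)\lesssim1$.

In case (a), let $\mathcal B(f,g)=f\cdot\bar g$ and $\vartheta=1/7$. In case (c), let $\mathcal B(f,g)=(N/\mu)^{1/2-\eta_0}\Pi_{\ge N}(f\cdot\overline{Pg})$ and $\vartheta=2\eta_0/7$. In both cases, unit waves for $W$ satisfy
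$$\|\mathcal B(w,w')\|_{A(J)}^2\lesssim\min(\omega_w(J),\omega_{w'}(J))^\vartheta.$$
For (a) this is Proposition 4.3. For (c), apply Proposition 4.3 to translates, use Minkowski's inequality, and take a geometric mean with Corollary 4.2(b). By Proposition 4.1(a) and density, the estimate extends to $L^2$ data.

Define $p\in(2,4]$ by $2/p=1-\vartheta$. By (F3), it suffices to consider
$$f=\sum_J1_Js_Jw_J,\qquad g=\sum_{J'}1_{J'}s'_{J'}w'_{J'},$$
with unit waves $w_J,w'_{J'}$ and nonnegative sequences $s,s'$ in the unit ball of $\ell^p$.

If $J$ and $J'$ overlap, the left endpoint of one lies in the other. By symmetry, consider the pairs in which the left endpoint of $J$ lies in $J'$, and write $J\to J'$. Put $x_{J'}=\sum_{J\to J'}s_J^p$, so that $\sum x_{J'}\le1$. Hölder's inequality gives
$$\sum_{J'}(s'_{J'})^2\sum_{J\to J'}s_J^2\,\omega_{w'_{J'}}(J\cap J')^\vartheta\lesssim\sum_{J'}(s'_{J'})^2x_{J'}^{2/p}\le1.$$
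The last step uses Cauchy–Schwarz and $p\le4$. This proves (a) and (c).

For (b), take the single interval $J'=I$ and keep the factor $\omega_w(I)^{1/7}$ from Hölder's inequality. ∎

We also record a direct consequence of Duhamel's formula. Suppose $(i\partial_t+\Delta-W)f=\mathcal G$. The increment of $U^{-1}f$ over $J$ has norm $\sup_\phi|\int_J\langle\mathcal G,\phi\rangle dt|$, where $\phi$ ranges over the unit waves for $W$. Therefore
$$\|f-Uf(t_0)\|_V\lesssim\sup_{\text{partitions of }I}\Big(\sum_J\sup_\phi\Big|\int_J\langle\mathcal G,\phi\rangle dt\Big|^2\Big)^{1/2}. \tag{4.4}$$
If $\mathcal G=Zg$ with $Z$ scalar, the right side is at most $\|Z\|_{A'}\sup_\phi\|g\cdot\bar\phi\|_A$.

## 5. One component of the effective system

Let $g_0\neq0$ be a real radial Schwartz function with Fourier support in $|\xi|\le\frac12$. Put
$$k(x)=c\int_{|x|}^\infty s\,g_0(s)^2ds,$$
with $c$ chosen so that $\int k=1$. Since $\nabla k=-cxg_0^2$, the function $k$ is Schwartz and has Fourier support in the unit ball. It is also nonnegative and radially nonincreasing.

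Define the smoothed interaction
$$\Phi=|\nabla|^{2-d}k.$$
Convolution preserves the class of nonnegative, radially nonincreasing functions, so $\Phi$ belongs to that class. It has Fourier support in the unit ball and satisfies $\Phi\lesssim\langle x\rangle^{-2}$.

Fix $M>0$ and set
$$\Lambda=C_0(1+M),\qquad a=\Lambda^{-60},\qquad\varepsilon=\Lambda a^{8/7}.$$
Here $C_0$ is large, depending only on $d$. Implicit constants do not depend on $C_0$.

**Lemma 5.1.** *Let $w$ be a wave of mass $m\in(0,M]$ with potential $W=\Phi*|w|^2+e$. Suppose that $\hat e$ is supported in the unit ball, that $\|W\|_E\lesssim a$, and that $\|e\|_E\lesssim\varepsilon$. Put*
$$\lambda^2=m^{-1}\min_{\zeta\in\mathbb R^d}\|(\nabla-i\zeta)w(t_0)\|_2^2.$$
*Then*
$$\||w|^2\|_B^2\lesssim m^2\big(\Lambda^{-5/2}a^2+a^{-5}\lambda^2\big).$$

*Proof.* A Galilean transformation translates densities and potentials at each time. So we may assume that the minimum is attained at $\zeta=0$. Put $\rho=|w|^2$ and $\kappa^2=m^{-1}\sup_I\|\nabla w\|_2^2$.

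*Step 1: the Morawetz estimate.* Differentiating (4.1) in $y$ at $y=0$ gives
$$\frac d{dt}\iint\beta_\mu\cdot\xi\,F_{w,w}=2\iint h_\mu F_{w,w}-2\iint\beta_\mu(x-x')\cdot\nabla W(x)\rho(x)\rho(x')\,dx\,dx'.$$
After symmetrization, the contribution of $\Phi*\rho$ to the right side is
$$-\iiint\big[\beta_\mu(x-x')-\beta_\mu(x''-x')\big]\cdot\nabla\Phi(x-x'')\,\rho(x)\rho(x')\rho(x'').$$
This is nonnegative, because $\beta_\mu$ is the gradient of a convex function and $-\nabla\Phi(z)$ is a nonnegative multiple of $z$.

By (F2) and (2.1), the contribution of $e$ has time integral $O(m\varepsilon\|\rho\|_B)$. By (3.3), the boundary terms are $O(m^2\kappa)$. Let $\mu\to\infty$, and use Fatou's lemma and Lemma 3.1(b). We obtain $\|\rho\|_B^2\lesssim m^2\kappa+m\varepsilon\|\rho\|_B$, and hence
$$\|\rho\|_B^2\lesssim m^2(\kappa+\varepsilon^2).$$
Since $\varepsilon^2\le\Lambda^{-5/2}a^2$, it remains to bound $\kappa$.

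*Step 2: the case $\lambda>a^3$.* We have $(i\partial_t+\Delta-W)\nabla w=(\nabla W)w$. By (4.4), (2.2) and Proposition 4.1(a),
$$\kappa\lesssim\lambda+a\lesssim a^{-5}\lambda^2.$$
This finishes the case $\lambda>a^3$. From now on, assume $\lambda\le a^3$.

*Step 3: the momentum density.* With $\ell=a^{1.98}$, we claim that
$$\|\Pi_{\le1}(\nabla w\cdot\bar w)\|_B\lesssim m\,\ell^{3/2-\eta_0}. \tag{5.1}$$
This is a statement about the linear equation with potential $W$. So we may divide $w$ by $m^{1/2}$ and rescale frequency $\ell$ to $1$. Then $\|W\|_E\lesssim a\ell^{-1/2}\ll1$, the support of $\hat W$ lies in $|\xi|\le1/\ell$, and $\|\nabla w(t_0)\|_2\le1$.

Use the Littlewood–Paley decomposition
$$w=P_1w+\sum_{\mu=2,4,\dots}\ \sum_{j=1}^d\mu^{-1}P_{\mu,j}\partial_jw.$$
The multipliers at scale $\mu$ have symbols supported in $|\xi|\le2\mu$ and kernels bounded in $L^1$. For $N\ge1$, Lemma 4.4(c) gives
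$$\|\Pi_{\ge N}(f\cdot\bar w)\|_A\lesssim N^{\eta_0-1/2}\|f\|_V(1+\|\nabla w\|_V).$$
On $|\xi|\sim N$, the weight of $B$ is comparable to $N$ times the weight of $A$. Sum over dyadic $N\le1/\ell$, and use Lemma 4.4(a) for $|\xi|\le1$. This yields
$$\|\Pi_{\le1/\ell}(f\cdot\bar w)\|_B\lesssim\ell^{-\eta_0}\|f\|_V(1+\|\nabla w\|_V). \tag{5.2}$$

Apply (4.4) to $\nabla w$, estimating the forcing by (2.1) and (5.2):
$$\|\nabla w\|_V\lesssim1+a\ell^{-1/2-\eta_0}(1+\|\nabla w\|_V).$$
Since $a\ell^{-1/2-\eta_0}\le a^{1/200}$ is small, $\|\nabla w\|_V\lesssim1$. Taking $f=\partial_jw$ in (5.2) and undoing the scaling proves (5.1).

*Step 4: the energy.* Put $\mathcal E=\|\nabla w\|_2^2+\frac12\langle\Phi*\rho,\rho\rangle$. Then
$$\frac{d\mathcal E}{dt}=-2\int\nabla e\cdot\mathrm{Im}(\nabla w\cdot\bar w)\,dx.$$
By Sobolev embedding,
$$0\le\langle\Phi*\rho,\rho\rangle\lesssim\|w\|_{2d/(d-1)}^4\lesssim m\|\nabla w\|_2^2.$$
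So $\mathcal E(t_0)\lesssim\Lambda m\lambda^2$. Together with (2.1) and (5.1), this gives
$$\kappa^2\lesssim\Lambda\lambda^2+\varepsilon\ell^{3/2-\eta_0}\lesssim\Lambda a^{4.1}.$$
Thus $\kappa\lesssim\Lambda^{1/2}a^{2.05}=\Lambda^{-5/2}a^2$. ∎

## 6. A frequency gap forces inactivity

Keep $\Lambda$, $a$ and $\varepsilon$ as above, and set
$$K=a^{-6},\qquad\sigma=a^{21},\qquad L=\sigma^{-3},\qquad\delta=a^{135}.$$

**Proposition 6.1.** *Let $u$ be an $H^\infty$ solution of (1.1) of mass $M$ on a compact interval $I$, and put $\rho=|u|^2$. Suppose that, for some $R\ge1$,*
$$\|\rho\|_A=a,\qquad\|\Pi_{>R}\rho\|_A\le a/2.$$
*Then for every $t_0\in I$, the measure $d\nu=|\hat u(t_0,\xi)|^2d\xi$ satisfies*
$$(\nu\otimes\nu)\{(\xi,\eta):\delta\le|\xi-\eta|\le R/\delta\}>\delta.$$

*Proof.* Suppose instead that
$$(\nu\otimes\nu)\{\delta\le|\xi-\eta|\le R/\delta\}\le\delta. \tag{6.1}$$
We will show that $\|\Pi_{\le R}\rho\|_A\lesssim\Lambda^{-1/4}a$. For large $C_0$, this contradicts the hypotheses.

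**Step 1: smoothing the potential.** Let $W=\Phi*\rho$ and $Z=|\nabla|^{2-d}(\rho-k*\rho)$. Comparing weights gives
$$\|W\|_E+\|Z\|_{A'}\lesssim a.$$
Let $U$ and $V$ be the propagator and norm associated with $W$, and put $v=Uu(t_0)$.

Since $(i\partial_t+\Delta-W)u=Zu$, estimate (4.4) and Lemma 4.4(a) give $\|u-v\|_V\lesssim a\|u\|_V$. As $a$ is small, it follows that
$$\|u-v\|_V\lesssim aM^{1/2}.$$
Lemma 4.4(a) then gives $\||v|^2\|_A\lesssim\Lambda a$. Using this in Lemma 4.4(b), we get
$$\|(u-v)\cdot\bar v\|_A\lesssim aM(\Lambda a/M)^{1/7}\le\varepsilon.$$
Also $\||u-v|^2\|_A\lesssim a^2M$. Therefore
$$\|\rho-|v|^2\|_A\lesssim\varepsilon. \tag{6.2}$$

**Step 2: frequencies between $K$ and $R$.** Sum Lemma 3.1(c) over those $N\in\{K,2K,4K,\dots\}$ with $N\le R$, and apply Proposition 4.1(b). This gives
$$\|\Pi_{>K}\Pi_{\le R}|v|^2\|_A^2\lesssim\sum_{t\in\partial I}\iint\min\Big(\frac{|\xi|}K,1,\frac R{|\xi|}\Big)F_{v,v}(t)+M^2aK^{-1/2}.$$
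The minimum is $O(K^{-1/2}+q(\xi))$, where
$$q(\xi)=e^{-|\xi|^2/(KR)^2}-e^{-|\xi|^2/K}\in[0,1].$$
Indeed, $q\gtrsim1$ for $K^{1/2}\le|\xi|\le KR$, and the minimum is at most $K^{-1/2}$ elsewhere.

By Proposition 4.1(c), the integral $\iint qF_{v,v}(t)$ varies by $O(M^2aK^{-1/4})$ on $I$. Moreover, $q\le K^{-1}$ outside the range $1\le|\xi|\le K^2R$. So by (3.3) and (6.1), its value at $t_0$ is at most $M^2/K+\delta$. Together with (6.2), this gives
$$\|\Pi_{>K}\Pi_{\le R}\rho\|_A^2\lesssim\varepsilon^2+\Lambda^2a^{5/2}\lesssim\Lambda^{-1/2}a^2. \tag{6.3}$$

**Step 3: the modes.** Take a grid of frequency cubes of side $L$. Shrink each cube about its center to a cube $Q$ of side $(1-\sigma)L$. Averaging over translations of the grid, we can arrange that the $\nu$-mass outside the cubes $Q$ is $O(\sigma M)$. The same holds after keeping only finitely many cubes, each of positive mass. Put
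$$f_Q=1_Q(D)u(t_0),\qquad m_Q=\nu(Q),\qquad v_Q=Uf_Q.$$
By Proposition 4.1(a),
$$\Big\||v|^2-\Big|\sum_Qv_Q\Big|^2\Big\|_A\lesssim\sigma^{1/2}M. \tag{6.4}$$

Let $Q^{(j)}$ be the cube concentric with $Q$ of side $(1-\sigma+j\sigma/10)L$. Choose multipliers $P_Q$ and $P_Q'$ with real symbols as follows.

- The symbol of $P_Q$ equals $1$ on $Q$ and is supported in $Q^{(1)}$.
- The symbol of $P_Q'$ equals $1$ on $Q^{(2)}$ and is supported in $Q^{(3)}$.

We take both symbols to be products of indicator functions of intervals, mollified at a scale comparable to $\sigma L$. The one-dimensional kernels are then $O(\min(L,|y|^{-1})\langle\sigma Ly\rangle^{-3})$. Hence
$$|P_Q|+|P_Q'|\lesssim\log^d(1/\sigma)\lesssim\sigma^{-1/4},\qquad\int|y||\check P_Q(y)|\,dy\lesssim\sigma. \tag{6.5}$$

Put $\tilde v_Q=P_Qv_Q$ and $\rho_Q=|\tilde v_Q|^2$. Then $\tilde v_Q(t_0)=f_Q$ and
$$(i\partial_t+\Delta-W)\tilde v_Q=\int\check P_Q(y)(\delta_yW)\tau_yv_Q\,dy. \tag{6.6}$$
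Each $\tau_yv_Q$ is a wave. So by (2.2), (6.5) and Proposition 4.1(a), this forcing contributes $O(\sigma m_Q^{1/2})$ to the right side of (4.4). That bound remains valid when the test waves $\phi$ have any other potential of $E$ norm at most one. By Lemma 4.4(a),
$$\|\rho_Q-|v_Q|^2\|_A\lesssim\sigma m_Q. \tag{6.7}$$

Let $Q\ne Q'$, and let $\phi$ be any unit wave. Corollary 4.2(a) with $N=\sigma L/2$, together with (6.5), gives
$$\begin{aligned}\int_I\iint\langle x-x'\rangle^{-2}\rho_Q(x)\rho_{Q'}(x')&\lesssim\sigma m_Qm_{Q'},\\\int_I\iint\langle x-x'\rangle^{-2}|P_Q'\phi(x)|^2\rho_{Q'}(x')&\lesssim\sigma m_{Q'}.\end{aligned} \tag{6.8}$$

**Step 4: discarding the oscillatory cross terms.** For $f\in H^\infty$, the function $\tau_yUf$ solves the $W$-equation with forcing $(\delta_yW)\tau_yUf$. By (4.4), $\|\tau_yUf-U\tau_yf\|_V\lesssim|y|\|f\|_2$. It follows that
$$\big\|\tau_y|Uf|^2-|U\tau_yf|^2\big\|_A\lesssim|y|\|f\|_2^2.$$
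Here we use Lemma 4.4(a) when $|y|\le1$, and Proposition 4.1(a) when $|y|>1$.

Fix a smooth radial function $0\le\chi_0\le1$ that equals $1$ on $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Let $P=\chi_0(4D/(\sigma L))$. Integrating the last estimate against $\check P$ gives
$$\Big\|P|Uf|^2-\int\check P(y)|U\tau_yf|^2dy\Big\|_A\lesssim\sigma\|f\|_2^2. \tag{6.9}$$

Distinct cubes $Q$ and $Q'$ are at distance at least $\sigma L$. Therefore
$$\int\check P(y)\,\tau_yf_Q(x)\otimes\overline{\tau_yf_{Q'}(x')}\,dy=0\qquad\text{for all }x,x'.$$
Apply $U(t)$ in $x$ and its conjugate in $x'$. Then set $x=x'$ and take the trace. We obtain
$$\int\check P(y)\,U\tau_yf_Q\cdot\overline{U\tau_yf_{Q'}}\,dy=0.$$

Now apply (6.9) to $\sum_Qf_Q$ and to each $f_Q$, and subtract. The integrals cancel. Combine the result with (6.2), (6.4) and (6.7). Since $2K\le\sigma L/4$, we get
$$\Big\|\Pi_{\le2K}\Big(\rho-\sum_Q\rho_Q\Big)\Big\|_A\lesssim\varepsilon. \tag{6.10}$$

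For $N\ge1$ put
$$\|f\|_{(N)}^2=\int_I\int|\xi|^{3-d}\chi_0(\xi/N)|\hat f|^2d\xi\,dt.$$
Then $\|\Pi_{\le N}f\|_A\le\|f\|_{(N)}\le\|f\|_B$ and $\|f\|_{(N)}\lesssim N^{1/2}\|\Pi_{\le2N}f\|_A$. The kernel of this quadratic form is $O(N^3\langle Nz\rangle^{-3})$. So (6.8) gives
$$\Big\|\sum_Q\rho_Q\Big\|_{(N)}^2=\sum_Q\|\rho_Q\|_{(N)}^2+O(N^3\sigma M^2). \tag{6.11}$$
Taking $N=1$ and using (6.10), we find that $\|\Phi*\rho_Q\|_E\le\|\rho_Q\|_{(1)}\lesssim a$ for every $Q$.

**Step 5: the effective system.** Put
$$\Psi_Q=\Phi*\sum_{Q'\ne Q}\rho_{Q'}\ge0,\qquad W_Q=W-\Psi_Q=\Phi*\rho_Q+\Phi*\Big(\rho-\sum_{Q'}\rho_{Q'}\Big).$$
By Step 4, $\|W_Q\|_E\lesssim a$. Let $w_Q$ be the wave for $W_Q$ with $w_Q(t_0)=f_Q$.

The function $\tilde v_Q$ solves the $W_Q$-equation with two forcing terms: the one in (6.6), and $\Psi_Q\tilde v_Q$. The second has Fourier support in $Q^{(2)}$. So for every unit wave $\phi$ for $W_Q$,
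$$\Big|\int_J\langle\Psi_Q\tilde v_Q,\phi\rangle dt\Big|\le\Big(\int_J\int\Psi_Q\rho_Q\Big)^{1/2}\Big(\int_I\int\Psi_Q|P_Q'\phi|^2\Big)^{1/2}.$$
By (6.8) and $\Phi\lesssim\langle x\rangle^{-2}$, this term contributes $O(\sigma Mm_Q^{1/2})$ to (4.4).

Thus $\tilde v_Q-w_Q$ is $O(\sigma\Lambda m_Q^{1/2})$ in the $V$ norm associated with $W_Q$. Lemma 4.4(a) gives
$$\|\rho_Q-|w_Q|^2\|_A\lesssim\sigma\Lambda m_Q. \tag{6.12}$$
By (6.10) and (6.12), the modes therefore satisfy
$$i\partial_tw_Q+\Delta w_Q=(\Phi*|w_Q|^2+e_Q)w_Q,\qquad\|e_Q\|_E\lesssim\varepsilon,$$
with $\hat e_Q$ supported in the unit ball.

Lemma 5.1 applies to each $w_Q$. Its parameter $\lambda_Q$ satisfies
$$2m_Q^2\lambda_Q^2=\iint_{Q\times Q}|\xi-\eta|^2d\nu\,d\nu.$$
Each cube has diameter at most $\sqrt d\,L\le R/\delta$. So (6.1) gives
$$\sum_Qm_Q^2\lambda_Q^2\lesssim\delta^2M^2+L^2\delta\lesssim a^9.$$
Consequently,
$$\sum_Q\||w_Q|^2\|_B^2\lesssim M^2\Lambda^{-5/2}a^2+a^4\lesssim\Lambda^{-1/2}a^2.$$

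Finally, use (6.10), then (6.11) with $N=K$, and then (6.12):
$$\|\Pi_{\le K}\rho\|_A^2\lesssim\varepsilon^2+K^3\sigma M^2+K\sigma^2\Lambda^2M^2+\sum_Q\||w_Q|^2\|_B^2\lesssim\Lambda^{-1/2}a^2.$$
Together with (6.3), this gives the required contradiction. ∎

## 7. Proof of the theorem

Let $u$ be a nonzero $H^\infty$ solution of mass $M$, and put $\rho=|u|^2$. For a compact interval $J$ and $\ell>0$, define
$$S(J)=\int_J\int|\xi|^{2-d}|\hat\rho|^2d\xi\,dt,\qquad S_\ell(J)=\int_J\int|\xi|^{2-d}\min\Big(1,\frac{|\xi|}\ell\Big)|\hat\rho|^2d\xi\,dt.$$
The function $\ell\mapsto S_\ell(J)$ is continuous and decreases from $S(J)$ to $0$. The function $\ell\mapsto\ell S_\ell(J)$ is nondecreasing.

**Nested intervals.** Suppose that $S(I_0)>4^na^2$ for some compact interval $I_0$ and some integer $n\ge1$. Choose $\ell_0$ with $S_{\ell_0}(I_0)=a^2$.

Given $I_j$ and $\ell_j$ with $j<n$, split $I_j$ into four intervals on each of which $S_{\ell_j}=a^2/4$. Let $I_{j+1}$ be one of these with $S(I_{j+1})\ge S(I_j)/4$. Then $S(I_{j+1})>a^2$, so we can choose $\ell_{j+1}$ with $S_{\ell_{j+1}}(I_{j+1})=a^2$. The two monotonicity properties give $\ell_{j+1}\le\ell_j/4$.

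Fix a single time $t_0\in I_n$, and let $d\nu=|\hat u(t_0)|^2d\xi$. For each $j<n$, rescale frequency $\ell_{j+1}$ to $1$ and apply Proposition 6.1 on $I_{j+1}$ with $R=\ell_j/\ell_{j+1}$. Its hypotheses hold by construction. We obtain
$$(\nu\otimes\nu)\{\delta\ell_{j+1}\le|\xi-\eta|\le\ell_j/\delta\}>\delta\qquad(0\le j<n).$$

If the sets with indices $j<j'$ intersect, then
$$\delta\ell_{j+1}\le\ell_{j'}/\delta\le4^{-(j'-j-1)}\ell_{j+1}/\delta.$$
So each point lies in at most $2+\log_2(1/\delta)$ of these sets. The total mass of $\nu\otimes\nu$ is $M^2$, and $\delta=\Lambda^{-8100}$. Hence
$$n\le\delta^{-1}M^2\big(2+\log_2(1/\delta)\big)\lesssim\Lambda^{8103}.$$
Since $I_0$ was arbitrary,
$$S(\mathbb R)\le\exp\big(C(1+M)^{8103}\big).$$

**The Strichartz norm.** By Sobolev embedding,
$$\||\nabla|^{2-d}\rho\|_{L^2(J;L^d)}^2\lesssim S(J).$$
Split $\mathbb R$ into $O(1+S(\mathbb R))$ intervals on which $S$ is less than a small constant. On each of them, Hölder's inequality, the Strichartz estimates and mass conservation give
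$$\|u\|_{Y(J)}\lesssim M^{1/2}+S(J)^{1/2}\|u\|_{Y(J)}.$$
We absorb the last term, working first on compact subintervals, and then sum. This gives
$$\|u\|_Y^4\lesssim M^2(1+S(\mathbb R)),$$
which implies the stated bound.

**General data.** Approximate $u_0\in L^2(\mathbb R^d;\mathbb H)$ by $H^\infty$ data of mass at most $M$ with values in finite-dimensional subspaces. The corresponding solutions are uniformly bounded in $Y$.

By the Hölder and Hardy–Littlewood–Sobolev inequalities, the nonlinearity is a bounded trilinear map from $Y^3$ to the dual Strichartz space. For any two of these solutions, split $\mathbb R$ into a bounded number of intervals on which both have small $Y$ norm. The Strichartz estimates then show that the solutions form a Cauchy sequence in $L^\infty_tL^2_x\cap Y$.

The limit solves (1.1) and satisfies the same bound. The same difference estimate shows that it is unique among solutions in $C_tL^2_x$ with locally finite $Y$ norm. Its nonlinearity lies in the dual Strichartz space on all of $\mathbb R$, so $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\pm\infty$. ∎
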